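\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{mathtools}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\h}{\mathsf{h}}
\newcommand{\Kn}{\mathrm{K}3^{[n]}}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hdg}{Hdg}
\DeclareMathOperator{\ch}{ch}

\title[Algebraic cycles on varieties of $\mathrm{K}3^{[n]}$-type]{Algebraic cycles on hyper-K\"ahler varieties of $\mathrm{K}3^{[n]}$-type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the conjectures of Hodge and Tate for all powers of a hyper-K\"ahler variety of $\Kn$-type whose endomorphism field is a CM field. For all varieties of $\Kn$-type without real multiplication we obtain them up to dimension~$40$, and up to dimension~$504$ if the Picard number is one.
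\end{abstract}

\maketitle

\section{Introduction}

There are few locally complete families of varieties of large dimension for which the Hodge conjecture is both non-trivial and known. Hyper-K\"ahler geometry has recently supplied an infinite series of them. For varieties of generalized Kummer type, the conjecture was proven by Floccari \cite{Flo23} in dimension~$6$, by Floccari and Varesco \cite{FV} in dimension~$4$, and then by Floccari and Fu \cite{FF} and by Wen and Wen \cite{WW} in all dimensions and for all powers.

The other infinite series of known hyper-K\"ahler varieties consists of the projective deformations of Hilbert schemes of $n\geq 2$ points on K3 surfaces ($\Kn$-varieties for short). These have no odd cohomology, and hence no intermediate Jacobian to play the role that it has in the Kummer case. On the other hand, Charles and Markman \cite{CM} established the standard conjectures for them, and Markman \cite{Mar24} showed that rational Hodge isometries between their second cohomology groups are algebraic.

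A proof of the Hodge conjecture for products of K3 surfaces has been announced in \cite{OAI}. Our theorems do not depend on it. It would settle the case of $\Kn$-varieties of Picard number at least~$4$ (Remark~\ref{rmk:K3}). It does not apply to those of Picard number~$1$, whose transcendental lattice has rank~$22$ and is too large to come from a projective K3 surface.

Let $X$ be a $\Kn$-variety and let $T\subset H^2(X,\QQ)$ be the transcendental part of its second cohomology. By Zarhin \cite{Zar}, the algebra $E$ of Hodge endomorphisms of $T$ is either a totally real field or a CM field. We say that $X$ has \emph{real multiplication} if $E$ is totally real and different from $\QQ$. For positive integers $m$ and $k$ we put
\[
b(m,k)\coloneqq \sum_{i=1}^{m}\left\lceil \frac{i}{k}\right\rceil ,\qquad\text{so that}\quad b(m,1)=\frac{m(m+1)}{2}.
\]

\begin{theorem}\label{thm:main}
Let $X$ be a $\Kn$-variety and let $m=\dim_E T$.
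\begin{enumerate}[label=(\roman*)]
\item If $E$ is a CM field, the Hodge conjecture holds for all powers of $X$.
\item Assume that $E=\QQ$, or that $E$ is totally real and all Hodge classes in $H^4(X,\QQ)$ are algebraic. Then all Hodge classes in $H^{2j}(X^k,\QQ)$ are algebraic whenever $\min(j,2nk-j)<b(m,k)$.
\item Assume that $E$ is totally real. The Hodge conjecture holds for all powers of $X$ if and only if it holds for $H^4(X,\QQ)$ and the subspace $\bigwedge^m_E T\subset T^{\otimes m}$ consists of algebraic classes on $X^m$.
\end{enumerate}
\end{theorem}

Here $\bigwedge^m_E T$ is the rational subspace with complexification $\bigoplus_\sigma\bigwedge^m T_\sigma$, where $T\otimes\CC=\bigoplus_{\sigma\colon E\to\CC}T_\sigma$ is the eigenspace decomposition.

\begin{corollary}\label{cor:HC}
Let $X$ be a $\Kn$-variety of Picard number $\rho$ without real multiplication. The Hodge conjecture holds for $X$ if $n\leq 20$, or if $2n<(23-\rho)(24-\rho)$. In particular, it holds if $\rho=1$ and $n\leq 252$.
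\end{corollary}

The corollary applies to the very general member of every locally complete family of polarized $\Kn$-varieties of dimension at most $504$. These families have $20$ moduli, while a family with real multiplication by $E$ has at most $m-2\leq 9$ moduli.

The Mumford--Tate conjecture is known for $\Kn$-varieties, so we also obtain the arithmetic counterpart of these statements.

\begin{corollary}\label{cor:TC}
Let $X$ be a smooth projective variety over a finitely generated field $K\subset\CC$. If $X_\CC$ is as in Corollary~\ref{cor:HC}, the strong Tate conjecture holds for $X$: for any prime $\ell$, the Galois representations $H^{2j}_{\text{\'et}}(X_{\bar K},\QQ_\ell(j))$ are semisimple, and their invariants are spanned by classes of cycles on $X$. If $X_\CC$ is as in Theorem~\ref{thm:main}(i), the same is true for all powers of $X$.
\end{corollary}

These results fall short of the Hodge conjecture for all $\Kn$-varieties. We do not prove that real multiplication or the determinant classes in (iii) are algebraic in general, and we construct no cycles of a new kind. The proof shows how far the cycles constructed by Markman reach: they present the cohomology of $X$ as a quotient of a polynomial algebra on one copy of $T$ in each degree, and classical invariant theory then applies.

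These cycles were used to study the motive of $X$ in \cite{CM} and in \cite[\S4.2]{FF}, which are the closest earlier works; we claim no novelty for Lemma~\ref{lem:generators}. The use of isometries in the CM case is due to Ram\'on Mar\'i \cite{RM} and Buskin \cite{Bus} for K3 surfaces. The role of the determinant classes for powers of K3 surfaces is explained by Varesco \cite{Var}.

\section{Motives}

We use homological motives over $\CC$ with rational coefficients; see \cite{And}. Let $X$ be a $\Kn$-variety. It satisfies the standard conjectures by \cite{CM}. Its motive therefore has a K\"unneth decomposition $\h(X)=\bigoplus_j\h^{2j}(X)$, and it generates a semisimple abelian tensor category; see \cite{Jan} and \cite[Theorem~4.1]{Ara}. As $X$ has no odd cohomology, this category is Tannakian, with Betti realization as a fibre functor.

Consider the motive $\bigoplus_j\h^{2j}(X)(j)$, its realization
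\[
H\coloneqq\bigoplus_j H^{2j}(X,\QQ(j)),
\]
and its Tannakian group $G\subset\mathrm{GL}(H)$. We give $H^{2j}$ degree $j$, identify $H^{\otimes k}$ with the cohomology of $X^k$, and omit Tate twists from now on. The group $G$ has the following properties.
\begin{itemize}
\item A class in $H^{\otimes k}$ is algebraic if and only if it is fixed by $G$.
\item Algebraic correspondences are $G$-equivariant. In particular, $G$ acts on $H$ by automorphisms of graded algebras and preserves $\int_X$.
\item $G$ contains the Hodge group $\Hdg(X)$. The latter is reductive, and its invariants in $H^{\otimes k}$ are the Hodge classes.
\end{itemize}

Let $q$ be the Beauville--Bogomolov form, so that $H^2(X,\QQ)$ is the orthogonal sum of $\NS(X)_\QQ$ and $T$.

\begin{lemma}\label{lem:orthogonal}
The group $G$ fixes $\NS(X)_\QQ$ pointwise and acts on $T$ by isometries.
\end{lemma}
\begin{proof}
Divisor classes are algebraic, hence fixed. For an ample class $h$, the group $G$ thus preserves the form $(\alpha,\beta)\mapsto\int_X\alpha\beta h^{2n-2}$. By the Fujiki relation, this form is a non-zero multiple of
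\[
q(h)\,q(\alpha,\beta)+(2n-2)\,q(\alpha,h)\,q(\beta,h).
\]
The orthogonal complement of $\NS(X)_\QQ$ with respect to it is again $T$, and its restriction to $T$ is a non-zero multiple of $q$.
\end{proof}

We write $G_T$ for the image of $G$ in $\mathrm{O}(T,q)$. The image of $\Hdg(X)$ is the Hodge group $\Hdg(T)$ of $T$, and so
\[
\Hdg(T)\subset G_T\subset \mathrm{O}(T,q).
\]

\section{Some known results}

The group on the left was computed by Zarhin. Let $C\subset \mathrm{O}(T,q)$ be the centralizer of $E$.

\begin{theorem}[\cite{Zar}]\label{thm:zarhin}
If $E$ is a CM field, the adjoint of $e\in E$ with respect to $q$ is $\bar e$, and $\Hdg(T)=C$. If $E$ is totally real, its elements are self-adjoint, and
\[
\Hdg(T)_\CC=\prod_\sigma\mathrm{SO}(T_\sigma)\ \subset\ C_\CC=\prod_\sigma\mathrm{O}(T_\sigma).
\]
\end{theorem}

The cycles that we need come from two theorems of Markman.

\begin{theorem}[\cite{Mar24}]\label{thm:isometries}
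Let $X$ and $Y$ be $\Kn$-varieties of the same dimension. Any Hodge isometry $H^2(X,\QQ)\to H^2(Y,\QQ)$ is induced by an algebraic correspondence.
\end{theorem}

To state the second one, let $M$ be a smooth projective fine moduli space of stable sheaves on a K3 surface $S$, of dimension $2n$, with universal sheaf $\mathcal U$. Let $\mathcal U_1,\mathcal U_2$ be its two pull-backs to $M\times S\times M$, and let $\pi$ be the projection to $M\times M$. The complex $R\pi_*R\mathcal{H}om(\mathcal U_1,\mathcal U_2)$ has two non-zero cohomology sheaves: a reflexive sheaf $\mathcal E$ of rank $2n-2$ in degree $1$, and $\mathcal O_\Delta$ in degree $2$. Put
\[
\kappa(\mathcal E)\coloneqq\ch(\mathcal E)\exp\bigl(-c_1(\mathcal E)/(2n-2)\bigr).
\]

\begin{theorem}[{\cite{Mar20}; see also \cite{CM} and \cite[Theorem~4.10]{FF}}]\label{thm:kappa}
For any $\Kn$-variety $X$, there is a deformation of $X$ to such a moduli space $M$ for which the parallel transport of $\kappa(\mathcal E)$ is an algebraic class on $X\times X$.
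\end{theorem}

Finally, the following theorem of Floccari will take care of large Picard numbers. We denote by $\mathrm U$ the hyperbolic plane.

\begin{theorem}[{\cite[Theorem~1.2]{Flo26}}]\label{thm:floccari}
Let $S$ be a projective K3 surface. Assume that $H^2_{\mathrm{tr}}(S,\QQ)$ embeds isometrically into $(\mathrm U^{\oplus3}\oplus\langle -a\rangle)\otimes\QQ$ for some positive integer~$a$. Then the Hodge conjecture holds for all powers of $S$.
\end{theorem}

\section{Conclusion}

We first extract generators of the algebra $H$ from Theorem~\ref{thm:kappa}.

\begin{lemma}\label{lem:generators}
For $1\leq j\leq 2n$ there are $G$-equivariant linear maps $f_j\colon T\to H^{2j}(X,\QQ)$ whose images, together with the algebraic classes, generate $H$ as an algebra.
\end{lemma}
\begin{proof}
Let $M$ be given by Theorem~\ref{thm:kappa}. Let $\Lambda=H^\bullet(S,\QQ)$, with the Mukai pairing, and let $v\in\Lambda$ be the Mukai vector of $M$, so that $(v,v)=2n-2$. For $\ell\in H^2(M,\QQ)$ consider the class
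\[
\ch(\mathcal U)\sqrt{\mathrm{td}_S}\,\exp(\ell)\in\Lambda\otimes H^\bullet(M,\QQ).
\]
Via the Mukai pairing, its components give linear maps $u_j\colon\Lambda\to H^{2j}(M,\QQ)$, with $u_0(x)=(x,v)$. The class $u_1(v)$ is the sum of $(2n-2)\ell$ and a class independent of $\ell$. We choose $\ell$ so that $u_1(v)=0$.

The restriction of $u_1$ to $v^\perp$ does not depend on $\ell$. Up to sign it is Mukai's isomorphism $v^\perp\cong H^2(M,\QQ)$; see \cite{OG,Yos}. In particular $\ell$ lies in the image of $u_1$. The subalgebra generated by the images of the $u_j$ therefore contains all K\"unneth factors of $\ch(\mathcal U)$, and these generate $H^\bullet(M,\QQ)$ by \cite{Mar02}.

Let $(e_a)$ and $(e^a)$ be dual bases of $\Lambda$, and let $\ell_1,\ell_2$ be the pull-backs of $\ell$ to $M\times M$. The Grothendieck--Riemann--Roch theorem for $\pi$ gives
\[
\gamma\coloneqq\bigl(\ch(\mathcal E)-\ch(\mathcal O_\Delta)\bigr)\exp(\ell_2-\ell_1)=\sum_{i,j}(-1)^i\sum_a u_i(e_a)\otimes u_j(e^a).
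\]
Take the basis $(e_a)$ to consist of $v$ and a basis of $v^\perp$. The K\"unneth components of $\gamma$ in $H^0\otimes H^{2j}$ and in $H^2\otimes H^{2j}$ are then
\[
\gamma_{0,j}=1\otimes u_j(v),\qquad \gamma_{1,j}=-\sum_{e_a\in v^\perp}u_1(e_a)\otimes u_j(e^a).
\]
Viewed as a map $H^2(M,\QQ)^\vee\to H^{2j}(M,\QQ)$, the class $\gamma_{1,j}$ has image $u_j(v^\perp)$. Thus the classes $\gamma_{0,j}$ and the images of the maps $\gamma_{1,j}$ generate the cohomology of $M$.

The formulas also show that $\gamma_{0,1}=\gamma_{1,0}=0$. Since the diagonal has codimension greater than $1$, this means that $\ell_2-\ell_1=-c_1(\mathcal E)/(2n-2)$. As $\ell_2-\ell_1$ restricts to zero on the diagonal, we find
\[
\gamma=\kappa(\mathcal E)-\ch(\mathcal O_\Delta).
\]
Now transport $\gamma$ to $X\times X$, keeping the same notation. The class $\ch(\mathcal O_\Delta)$ goes to the corresponding class for the diagonal of $X$. Hence $\gamma$ is algebraic on $X\times X$ by Theorem~\ref{thm:kappa}, and so are its K\"unneth components. Parallel transport is an isomorphism of algebras. It follows that $H$ is generated by the algebraic classes $\gamma_{0,j}$ and by the images of the $G$-equivariant maps
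\[
\gamma_{1,j}\colon H^2(X,\QQ)^\vee\to H^{2j}(X,\QQ).
\]
By Lemma~\ref{lem:orthogonal}, the form $q$ identifies the source equivariantly with $\NS(X)_\QQ\oplus T$. The image of the first summand is fixed by $G$, so it consists of algebraic classes. We let $f_j$ be the restriction of $\gamma_{1,j}$ to the second summand.
\end{proof}

For $k\geq1$, let $V_k$ be a graded $\QQ$-vector space of dimension $k$ in each of the degrees $1,\dots,2n$. We place $T$ in degree $0$ and consider the graded polynomial algebra
\[
R_k\coloneqq\Sym^\bullet(T\otimes V_k),
\]
on which $\mathrm{O}(T,q)$ acts through $T$.

\begin{lemma}\label{lem:criterion}
Assume that the $\Hdg(T)$-invariant elements of $R_k$ of degree at most $j$ are fixed by $G_T$. Then all Hodge classes in $H^{2j}(X^k,\QQ)$ are algebraic.
\end{lemma}
\begin{proof}
Let $A\subset H^{\otimes k}$ be the subalgebra of algebraic classes. Applying Lemma~\ref{lem:generators} to each factor of $X^k$, we obtain a $G$-equivariant surjection of graded algebras
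\[
A\otimes R_k\longrightarrow H^{\otimes k}.
\]
As $\Hdg(X)$ is reductive, a Hodge class of degree $j$ lifts to a $\Hdg(X)$-invariant element of degree $j$ of the source. The action on $A$ is trivial, so by assumption this element is fixed by $G$. Its image is then fixed by $G$, which means that it is algebraic.
\end{proof}

\begin{lemma}\label{lem:invariants}
Assume that $E$ is totally real. Any $\Hdg(T)$-invariant element of $R_k$ of degree less than $b(m,k)$ is fixed by $C$.
\end{lemma}
\begin{proof}
We may extend scalars to $\CC$. By Theorem~\ref{thm:zarhin},
\[
(R_k\otimes\CC)^{\Hdg(T)}=\bigotimes_\sigma\Sym^\bullet(T_\sigma\otimes V_k)^{\mathrm{SO}(T_\sigma)}.
\]
By the first fundamental theorem of invariant theory \cite[Chapter~II]{Weyl}, the factor indexed by $\sigma$ is generated by $\mathrm{O}(T_\sigma)$-invariant elements and by the subspace $\bigwedge^mT_\sigma\otimes\bigwedge^mV_k$. If we list a homogeneous basis of $V_k$ by increasing degree, its $i$-th element has degree $\lceil i/k\rceil$. So $\bigwedge^mV_k$ vanishes in degrees less than $b(m,k)$. In these degrees each factor, and hence the tensor product, consists of invariants of $C_\CC=\prod_\sigma\mathrm{O}(T_\sigma)$.
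\end{proof}

We are now ready to prove the results stated in the introduction.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
(i) The elements $e\in E$ with $e\bar e=1$ span $E$ over $\QQ$. Indeed, their span $E'$ is a subfield. If $\bar x=-x$, then $e=(1+x)/(1-x)$ lies in $E'$, and so does $x=(e-1)/(e+1)$; and the elements with $\bar x=-x$ generate the CM field $E$.

Each $e$ with $e\bar e=1$, extended by the identity on $\NS(X)_\QQ$, is a Hodge isometry of $H^2(X,\QQ)$. It is algebraic by Theorem~\ref{thm:isometries}, so it commutes with $G$. Therefore $G_T\subset C$, and Theorem~\ref{thm:zarhin} gives $G_T=\Hdg(T)$. Lemma~\ref{lem:criterion} now applies for all $j$ and $k$.

(ii) We claim that $G_T\subset C$. For $E=\QQ$ this is Lemma~\ref{lem:orthogonal}. In general, each $e\in E$ is self-adjoint, and corresponds via $q$ to a Hodge class in $\Sym^2T$. Since $n\geq2$, cup-product embeds $\Sym^2T$ into $H^4(X,\QQ)$ by \cite{Ver}, and this embedding is $G$-equivariant. The image of $e$ is algebraic by assumption. Hence $e$ commutes with $G_T$, as claimed.

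Lemmas~\ref{lem:criterion} and~\ref{lem:invariants} give the statement for $j<b(m,k)$. For $j>nk$, the hard Lefschetz theorem shows that any Hodge class in $H^{2j}(X^k,\QQ)$ is the product of a power of an ample class with a Hodge class in $H^{2(2nk-j)}(X^k,\QQ)$. This covers the remaining values of $j$.

(iii) By Theorem~\ref{thm:zarhin}, the space $\bigwedge^m_ET$ consists of Hodge classes, so the two conditions are necessary. Conversely, the first one gives $G_T\subset C$, as in (ii). The second one says that $G_T$ acts with determinant $1$ on each $T_\sigma$. Thus $G_T=\Hdg(T)$, and we conclude by Lemma~\ref{lem:criterion}.
\end{proof}

For Corollary~\ref{cor:HC} we also need to compare $X$ with a K3 surface when $T$ is small. We denote by $\Lambda_{\mathrm K3}$ the K3 lattice.

\begin{lemma}\label{lem:K3}
Assume that $T$ embeds isometrically into $\Lambda_{\mathrm K3}\otimes\QQ$. Then $T$ is Hodge isometric to $H^2_{\mathrm{tr}}(S,\QQ)$ for a projective K3 surface $S$. If the Hodge conjecture holds for all powers of $S$, it holds for all powers of $X$.
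\end{lemma}
\begin{proof}
The surface $S$ exists by the surjectivity of the period map. It is projective because the orthogonal complement of $T$ in $\Lambda_{\mathrm K3}\otimes\QQ$ contains a vector of positive square.

The universal subscheme induces an algebraic Hodge isometry $H^2_{\mathrm{tr}}(S,\QQ)\to H^2_{\mathrm{tr}}(S^{[n]},\QQ)$. The quadratic spaces $H^2(S^{[n]},\QQ)$ and $H^2(X,\QQ)$ are isometric. By Witt's theorem, the Hodge isometry between their transcendental parts extends to an isometry between them. This extension is again a morphism of Hodge structures, hence algebraic by Theorem~\ref{thm:isometries}. We obtain an isomorphism $H^2_{\mathrm{tr}}(S,\QQ)\to T$ induced by a cycle on $S\times X$.

Under the assumption on $S$, all Hodge classes in all tensor powers of $T$ are therefore algebraic, and so they are fixed by $G_T$. As a representation of $\mathrm O(T,q)$, the algebra $R_k$ is a direct sum of direct summands of such tensor powers. Lemma~\ref{lem:criterion} gives the result.
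\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:HC}]
By Theorem~\ref{thm:main}(i) we may assume that $E=\QQ$, so that $m=23-\rho$. If $2n<m(m+1)$, then $n<b(m,1)$, and Theorem~\ref{thm:main}(ii) covers every degree. This inequality holds for $m=22$ and $n\leq252$. It also holds for $m\geq6$ and $n\leq20$.

There remains the case $m\leq5$. Adding negative definite summands, we embed $T$ into a rational quadratic space of signature $(2,3)$. This space is isotropic by Meyer's theorem, so it can be written as $\mathrm U_\QQ\oplus W\oplus\langle-a\rangle$, with $W$ of dimension $2$ and $a$ a positive integer. As $W\oplus W(-1)\cong\mathrm U_\QQ^{\oplus2}$, the space $T$ embeds into $(\mathrm U^{\oplus3}\oplus\langle-a\rangle)\otimes\QQ$, which in turn embeds into $\Lambda_{\mathrm K3}\otimes\QQ$. By Theorem~\ref{thm:floccari} and Lemma~\ref{lem:K3}, the Hodge conjecture holds for all powers of $X$.
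\end{proof}

\begin{remark}\label{rmk:K3}
If $\rho\geq4$, then $\dim T\leq19$, and $T$ embeds into $\Lambda_{\mathrm K3}\otimes\QQ$ by the Hasse--Minkowski theorem. The result announced in \cite{OAI} would then give the Hodge conjecture for all powers of $X$, by Lemma~\ref{lem:K3}. Together with Theorem~\ref{thm:main}, it would leave open only the two kinds of classes in (iii), for $\rho\leq3$ and $E$ totally real.
\end{remark}

\begin{remark}
The bound $b(m,1)$ cannot be improved without proving that a determinant class is algebraic. Let $X=S^{[n]}$, with $E=\QQ$ and $n\geq b(m,1)$. Complete the partition $(m,m-1,\dots,1)$ to a partition of $n$ by adding parts equal to $1$. The corresponding summand in the decomposition of de Cataldo and Migliorini \cite{dCM} gives an algebraic embedding of $T^{\otimes m}$ into $H^{m(m+1)}(X,\QQ)$, with an algebraic left inverse. So the Hodge conjecture for $X$ in codimension $b(m,1)$ implies that $\bigwedge^mT$ is algebraic on $S^m$.
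\end{remark}

\begin{proof}[Proof of Corollary~\ref{cor:TC}]
The Mumford--Tate conjecture holds for $X$ by \cite[Theorem~1.18]{FFZ}. It then holds for each power $X^k$, because passing from $X$ to $X^k$ changes neither the Mumford--Tate group nor the $\ell$-adic monodromy group of the total cohomology. For a variety satisfying the Mumford--Tate conjecture, the Hodge conjecture implies the strong Tate conjecture; see \cite[Proposition~2.3.2]{Moo}. We conclude by Corollary~\ref{cor:HC} and Theorem~\ref{thm:main}(i).
\end{proof}

\end{document}
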